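\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\gr}{\operatorname{gr}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\title[Embeddings in nilpotent K\"ahler groups]{Formality and embeddings of nilpotent groups in nilpotent K\"ahler groups}
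\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every finitely generated nilpotent group is a subgroup of a nilpotent group which is the fundamental group of a smooth complex projective surface. With a theorem of Delzant, it follows that a group embeds in a virtually solvable K\"ahler group if and only if it is finitely generated and virtually nilpotent. In particular the derived length of torsion-free solvable K\"ahler groups is unbounded.
\end{abstract}
\maketitle

\section{Introduction}

Compact K\"ahler manifolds are formal \cite{DGMS}, and this is a basic test for deciding which spaces with solvable fundamental group can be K\"ahler. A nilmanifold which is formal, or has the hard Lefschetz property, is a torus \cite{H,BG}. For a torsion-free virtually polycyclic group $\Gamma$, Kasuya \cite{K} related these two properties of $K(\Gamma,1)$ to the unipotent hull ${\bf U}_{\Gamma}$. He showed that neither gives an obstruction when ${\bf U}_{\Gamma}$ is abelian. Baues and Cort\'es \cite{BC} proved that $\Gamma$ is virtually abelian if some compact K\"ahler manifold is a $K(\Gamma,1)$.

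The purpose of this paper is to find out how large $\Gamma$ and ${\bf U}_{\Gamma}$ can be when the K\"ahler manifold is not required to be aspherical. The fundamental group of a compact K\"ahler manifold is called a \emph{K\"ahler group}. Delzant \cite{Dz}, extending work of Arapura and Nori \cite{AN}, proved that a virtually solvable K\"ahler group is virtually nilpotent. For a torsion-free nilpotent K\"ahler group, ${\bf U}_{\Gamma}$ is the Malcev completion, and formality forces its Lie algebra to have a quadratic presentation.

Non-abelian examples were found by Sommese and Van de Ven \cite{SV}, Campana \cite{Ca}, and Carlson and Toledo \cite{CT}. They have nilpotency class two. Campana asked whether a larger class is possible, and this question is listed as open in \cite{PR}. Up to finite index, the bound two holds for special varieties \cite{CDHP} and for aspherical varieties \cite{R}. In the non-compact case, Polevoy and Rogov \cite{PR} have constructed an affine surface whose fundamental group is virtually nilpotent of rational class three, and they report quasi-projective examples of higher class due to Shimoji.

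We prove that nilpotent K\"ahler groups contain all finitely generated nilpotent groups.

\begin{theorem}\label{main}
Let $\Delta$ be a finitely generated nilpotent group. Then there is a smooth complex projective surface $X$ such that $\pi_{1}(X)$ is nilpotent and has a subgroup isomorphic to $\Delta$. If $\Delta$ is torsion-free, then $\pi_{1}(X)$ can be taken torsion-free.
\end{theorem}

Hence Delzant's theorem is the only restriction on the subgroups of virtually solvable K\"ahler groups:

\begin{corollary}\label{cor1}
For a group $\Delta$, the following conditions are equivalent:\\
$(1)$ $\Delta$ is finitely generated and virtually nilpotent.\\
$(2)$ $\Delta$ embeds in a virtually nilpotent group which is the fundamental group of a smooth projective surface.\\
$(3)$ $\Delta$ embeds in a virtually solvable K\"ahler group.
\end{corollary}

\begin{corollary}\label{cor2}
Every unipotent $\Q$-algebraic group is a subgroup of the unipotent hull of a torsion-free nilpotent K\"ahler group. In particular, for every $d$ there is a torsion-free solvable K\"ahler group all of whose finite index subgroups have derived length at least $d$.
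\end{corollary}

The surfaces which we construct are resolutions of branched coverings of $\PP^{1}\times\PP^{1}$. The first factor is a rational curve in a space of simplices. The second factor parametrizes quadruples of points on a line, together with an octahedral local system. There is one branch curve for each face of the simplex in a range of dimensions. By collapsing the simplex to a flag, we find many commuting normal subgroups and deduce that the fundamental group is virtually solvable. On the other hand, the incidences between faces give a matrix $\omega$ of degree one cohomology classes with $\omega\cup\omega=0$. By formality, $\omega$ detects a unitriangular subgroup of any prescribed size.

Several ingredients come from earlier work. Indexing a triangular system by the faces of a simplex goes back to the Schl\"afli formula and to Aomoto \cite{Ao}. The local system $\cN$ of Section \ref{pencil} is a middle convolution in the sense of Katz \cite{Kz}. Isomonodromic families with octahedral monodromy were studied by Hitchin \cite{Hi}. Lemma \ref{three} belongs to the theory of complex crystallographic reflection groups (see \cite{Ma}), and Lemma \ref{curve} uses an elementary case of an idea of Koll\'ar \cite{Ko}.

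{\em Notations and terminology}:
Varieties are over $\C$. We write $[g,h]=ghg^{-1}h^{-1}$. A \emph{meridian} of a divisor is a loop freely homotopic to the boundary of a small disc transversal to it at a general point of a component. We denote by $U_{m}(\Z)$ the group of upper unitriangular integral $m\times m$ matrices, and by $\mathfrak n_{m}$ the $\Q$-Lie algebra of strictly upper triangular matrices.

\section{Formality and finite local systems}

We use the following standard facts without comment. If $Y_{0}$ is a dense Zariski open subset of a smooth variety $Y$, then $\pi_{1}(Y_{0})\to\pi_{1}(Y)$ is onto, and its kernel is normally generated by the meridians of the divisors in $Y\setminus Y_{0}$. Removing a closed subset of codimension at least two from $Y$ changes neither $\pi_{1}$ nor $H^{2}$. A proper birational morphism of smooth varieties induces an isomorphism on $\pi_{1}$.

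\begin{lemma}[{\cite[Lemma 1.5]{N}}]\label{nori}
Let $f:Y\to T$ be a dominant morphism of smooth varieties with connected general fibre $F$. Then $f$ is a topological fibre bundle over a dense Zariski open set. Suppose that, outside a subset of $T$ of codimension at least two, every fibre contains a point at which $f$ is smooth. Then $\pi_{1}(F)\to\pi_{1}(Y)\to\pi_{1}(T)\to1$ is exact.
\end{lemma}

Let $\gr\Gamma$ be the graded Lie ring of the lower central series of a group $\Gamma$. For a formal manifold $X$, the Lie algebra $\gr\pi_{1}(X)\otimes\C$ is the free Lie algebra on $H_{1}(X,\C)$ modulo the ideal generated by the image of $H_{2}(X,\C)\to\bigwedge^{2}H_{1}(X,\C)$. Hence we have:

\begin{theorem}[\cite{DGMS}]\label{formal}
Let $X$ be a compact K\"ahler manifold and $L$ a finite-dimensional complex vector space. If $\omega\in H^{1}(X,\C)\otimes\End(L)$ satisfies $\omega\cup\omega=0$, then $\omega:H_{1}(X,\C)\to\End(L)$ extends to a homomorphism of Lie algebras $\gr\pi_{1}(X)\otimes\C\to\End(L)$.
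\end{theorem}

A \emph{finite local system} on a smooth variety $Y$ means a complex local system $\cL$ with finite monodromy on some dense Zariski open subset $Y_{0}$. Let $L$ be its fibre. Take a connected finite Galois covering of $Y_{0}$, with group $\Sigma$, on which $\cL$ is trivial. Let $Y'$ be the normalization of $Y$ in this covering and $\tilde Y$ a smooth projective model of $Y'$. We put
\[
H^{q}(Y,\cL)=(H^{q}(Y',\C)\otimes L)^{\Sigma},\qquad \bar H^{1}(\cL)=(H^{1}(\tilde Y,\C)\otimes L)^{\Sigma}.
\]
These spaces do not depend on the choices. The first has cup products, and it is functorial for morphisms whose image meets $Y_{0}$. The second is functorial for rational maps whose image meets $Y_{0}$, and it maps to $H^{1}(Y,\cL)$ if $Y'$ is smooth.

A class $\alpha\in\bar H^{1}(\cL)$ defines a homomorphism
\[
\alpha:\ker\bigl(\pi_{1}(Y_{0})\to GL(L)\bigr)\longrightarrow L,
\]
which is equivariant for conjugation by $\pi_{1}(Y_{0})$. We call its values the \emph{periods} of $\alpha$. If a power of a meridian of a divisor in $Y\setminus Y_{0}$ has trivial monodromy, then its period is zero, because it lifts to the boundary of a disc in a smooth projective model of the covering.

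\section{A pencil of binary quartics}\label{pencil}

\subsection{\bf Two virtually solvable groups}
Let $R\subset U(2)$ be the group generated by
\[
a=\begin{pmatrix}i&0\\0&1\end{pmatrix},\qquad b=\frac12\begin{pmatrix}1+i&i-1\\ i-1&1+i\end{pmatrix}.
\]
It has order $96$ and the presentation $\langle a,b\mid aba=bab,\ a^{4}=1\rangle$ (see \cite{Co}). Its image in $PU(2)=SO(3)$ is the rotation group $O$ of the cube. Each of the six quarter turns in $O$ has a unique lift to $R$ with eigenvalues $i$ and $1$. The lifts of two mutually inverse quarter turns commute, and their product is the scalar $i$. The lifts of two quarter turns with different axes satisfy the braid relation $xyx=yxy$.

\begin{lemma}\label{three}
Let $H$ be a group generated by elements $a,a',b$ such that $a^{4}=1$, $[a,a']=1$, and $b$ satisfies the braid relation with both $a$ and $a'$. Put $z=aa'$. Then there are a central element $\kappa$, a normal subgroup $T$ of finite index, and a subgroup $M$ such that $T/\langle\kappa\rangle$ is abelian and
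\[
a'\in T\langle a,b\rangle,\qquad \kappa\in M\subset\langle b,z^{-1}bz\rangle,\qquad T=M\cdot aMa^{-1}=M\cdot a'Ma'^{-1}.
\]
\end{lemma}
\begin{proof}
The subgroup $\langle a,b\rangle$ is a quotient of $R$, and so $R$ acts on $H$ by conjugation. The element $\rho=b^{2}ab^{-2}$ has the matrix ${\rm diag}(1,i)$. Hence $t=a'\rho^{-1}$ commutes with $a$. The stabilizer of $r_{0}=(0,1)\in\C^{2}$ in $R$ is $\langle a\rangle$. The orbit of $r_{0}$ consists of the $24$ vectors
\[
(i^{k},0),\qquad(0,i^{k}),\qquad\tfrac12(\pm1\pm i,\pm1\pm i),
\]
which form a root system of type $D_{4}$ in $\R^{4}$. For a root $r=gr_{0}$ put $t_{r}=gtg^{-1}$. The subgroup $T$ generated by the $t_{r}$ is normal, and $H=T\langle a,b\rangle$.

Let $g=ba^{-1}$, $r_{j}=g^{j}r_{0}$ and $t_{j}=t_{r_{j}}$. We have
\[
r_{1}=br_{0},\qquad r_{2}=\rho br_{0}=r_{1}-r_{0}=\tfrac{i-1}{2}(1,1),\qquad r_{j+3}=-r_{j}.
\]
Substitute $a'=t\rho$ in $a'ba'=ba'b$ and use $\rho b\rho=b\rho b$. We get $t_{0}t_{2}=t_{1}$, and so $t_{j}t_{j+2}=t_{j+1}$ for all $j$. Then $t_{1}t_{4}=t_{0}t_{2}t_{4}=t_{0}t_{3}$, and so $\kappa=t_{j}t_{j+3}$ does not depend on $j$. The element $\kappa=t_{0}t_{3}=t_{3}t_{0}$ commutes with $g$, $a$ and $t$. Hence it is central. We also have $\kappa=[t_{0},t_{1}^{-1}]$.

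Let $M$ be generated by the $t_{r}$ with $r\in\{\pm r_{2},\pm ir_{2}\}$. It contains $\kappa$. The element $\zeta=a\rho$ has the scalar matrix $i$, and $z=t\zeta$. Hence
\[
z^{-1}bzb^{-1}=\zeta^{-1}t_{0}^{-1}t_{1}\zeta=t_{-ir_{2}}.
\]
Since $br_{2}=ir_{2}$, we get $M\subset\langle b,z^{-1}bz\rangle$.

For the remaining assertions we may assume $\kappa=1$. Then $t_{-r}=t_{r}^{-1}$ and $t_{0}t_{2}=t_{2}t_{0}=t_{1}$. The Hermitian product of $r_{0}$ and $r_{2}$ is not real. Hence $(r_{0},r_{2})$ and $(r_{2},r_{0})$ lie in two different free $R$-orbits, and these exhaust the $192$ ordered pairs of roots at angle $2\pi/3$. Thus $t_{r}t_{r'}=t_{r'}t_{r}=t_{r+r'}$ whenever $r+r'$ is a root. In particular $t_{r}$ and $t_{r'}$ commute if $r$ and $r'$ are not orthogonal. If they are orthogonal, then $r'$ is a sum of two roots which are not orthogonal to $r$. Hence $T$ is abelian.

The roots $r$ with $t_{r}\in M\cdot aMa^{-1}$ form a closed subsystem of rank four. It contains the non-orthogonal roots $r_{2}$ and $ar_{2}$, so it is not of type $4A_{1}$. Hence it is all of $D_{4}$. Since $a'$ acts on $T$ as $\rho$ does, the same argument applies to $a'$.
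\end{proof}

\begin{lemma}\label{four}
Let $\Phi$ be generated by elements $a,a',b,b'$ of order dividing four. Suppose that each of $a,a'$ satisfies the braid relation with each of $b,b'$, and that
\[
[a,a']=[b,b']=[z^{-1}bz,b']=1,\qquad z=aa'.
\]
Then $\Phi$ is virtually solvable.
\end{lemma}
\begin{proof}
Take $\kappa,T,M$ for the subgroup $\langle a,a',b\rangle$. The element $b'$ centralizes $M$. Hence $\kappa$ is central in $\Phi$, and we may assume $\kappa=1$. Put $M_{1}=aMa^{-1}$ and $M_{2}=b'M_{1}b'^{-1}$. Conjugation by $b'$ sends $T=MM_{1}$ to $MM_{2}$. By the braid relation, $a$ centralizes $M_{2}$, and conjugation by $ab'$ sends $M,M_{1},a$ to $M_{1},M_{2},b'$. Hence $M_{1}M_{2}$ is abelian and is normalized by $b'$.

It follows that $\hat T=MM_{1}M_{2}=\langle T,b'Tb'^{-1}\rangle$ is abelian and is normalized by $a$ and $b'$. The same argument with $a'$ in place of $a$ shows that $a'$ normalizes $\hat T$. So does $b$, since it normalizes $T$ and commutes with $b'$. The quotient $\Phi/\hat T$ is generated by $b,b',a$, and it is virtually solvable by Lemma \ref{three}.
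\end{proof}

\subsection{\bf The parameter line}
Consider the roots in $\PP^{1}$ of $x^{4}+2\mu x^{2}+1$, for $\mu\in\PP^{1}$. They are distinct unless $\mu\in\{1,-1,\infty\}$, and at these three values they collide in two pairs. Near each of these values there is a standard system of meridians $x_{1},\dots,x_{4}$ on which the local monodromy is $\sigma_{1}\sigma_{3}$. Here $\sigma_{j}$ is the half twist $(x_{j},x_{j+1})\mapsto(x_{j}x_{j+1}x_{j}^{-1},x_{j})$.

One cross-ratio of the roots is $(\mu+1)/(\mu-1)$. Hence every motion of the four points is induced by a path of $\mu$, up to a continuous family of M\"obius transformations. Applying this to a motion which shrinks a given arc, we get:
\begin{enumerate}
\item[$(*)$] Every embedded arc which joins two roots and avoids the others becomes, after transport along some path of $\mu$, isotopic to the short arc between two colliding roots.
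\end{enumerate}

We count the surjections from the group $\langle x_{1},\dots,x_{4}\mid x_{1}x_{2}x_{3}x_{4}=1\rangle$ onto $O$ which send each $x_{j}$ to a quarter turn. The image of $x_{1}x_{2}$ cannot have order two, since then all four axes would coincide. It is trivial for $6\cdot4$ surjections, and it has order three for $8\cdot3\cdot3$ surjections. Hence there are $1+3$ conjugacy classes. The braid $\sigma_{1}\sigma_{3}$ fixes the first class. It permutes the other three cyclically, because its square conjugates the first pair by $x_{1}x_{2}$ and the second pair by $(x_{1}x_{2})^{-1}$.

These classes form a covering $\Lambda_{0}$ of the $\mu$-line of degree four. It is connected. Otherwise some class would be fixed by all monodromies, and by $(*)$ it would kill both $x_{1}x_{2}$ and $x_{2}x_{3}$, so that its image would be cyclic. By the Riemann--Hurwitz formula, $\Lambda_{0}$ has genus zero. It has three unramified points over $\{1,-1,\infty\}$. Let $\Lambda\to\Lambda_{0}$ be the $(\Z/2)^{2}$-covering branched at these three points. Then $\Lambda\cong\PP^{1}$.

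Let $C\subset\Lambda\times\PP^{1}$ be the curve of roots, with fibres $C_{\lambda}$. We call $\lambda$ \emph{special} if it lies over $\{1,-1,\infty\}$, and we denote by $\Lambda^{\circ}$ the set of the other points. Over a special point, $C$ has two singular points of the form $u^{2}=t^{m}$. We have $m=2$ if the two local meridians are mutually inverse in $O$, and $m=3$ if they have different axes. Put
\[
W=(\Lambda\times\PP^{1})\setminus C,\qquad E=\{(\lambda,x,y)\mid(\lambda,x)\in W,\ (\lambda,y)\in W,\ x\ne y\}.
\]
Let $\Pi$ be the quotient of $\pi_{1}(E)$ by the fourth powers of all meridians of the divisors $\{x\in C_{\lambda}\}$ and $\{y\in C_{\lambda}\}$.

\begin{proposition}\label{edge}
$(1)$ The group $\Pi$ is virtually solvable.\\
$(2)$ Every point $(\lambda,x,y)\in\Lambda\times\PP^{1}\times\PP^{1}$ with $x\ne y$ has a neighbourhood $\Omega$ such that $\pi_{1}(\Omega\cap E)$ has finite image in $\Pi$.
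\end{proposition}
\begin{proof}
(1) Let $\Phi\subset\Pi$ be the image of the fundamental group of a general fibre $\PP^{1}\setminus(C_{\lambda}\cup\{y\})$ of the map $E\to W$, $(\lambda,x,y)\mapsto(\lambda,y)$. Two members of a standard system of meridians in the plane $\PP^{1}\setminus\{y\}$ determine an arc. By $(*)$ we can transport it to the short arc near a singular point of $C$. We carry $y$ along by the ambient isotopy, and then move $y$ away from both singular points without crossing the arc. Hence in $\pi_{1}(E)$ the two meridians satisfy the local relation of that singular point. Thus they commute if they are mutually inverse in $O$, and otherwise they satisfy the braid relation.

Near a special point with $m=2$ we find a standard system $(a,a',b,b')$ such that $aa'$ and $bb'$ are trivial in $O$. Half twists change its image in $\Phi$ to $(a,a',b',b)$, and then to $(zb'z^{-1},a,a',b)$ with $z=aa'$. Hence all the relations of Lemma \ref{four} hold, and $\Phi$ is virtually solvable.

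By Lemma \ref{nori}, $\Phi$ is normal and $\Pi/\Phi$ is the quotient of $\pi_{1}(W)$ by the fourth powers of the meridians of $C$. Since $\Lambda$ is simply connected, this quotient is generated by the fundamental group of a fibre of $W\to\Lambda$. Using the other projection $(\lambda,x,y)\mapsto(\lambda,x)$, we see that it is a homomorphic image of $\Phi$. This proves (1).

(2) Take a suitable product $\Omega$ of three discs, the last two of which are disjoint. Then $\pi_{1}(\Omega\cap E)$ is generated by the fundamental group of a slice on which $\lambda$ is constant and general. This slice is a product of two discs with at most two punctures each. If a disc has two punctures, their meridians commute or satisfy the braid relation. Hence the image of each factor in $\Pi$ is a quotient of $(\Z/4)^{2}$ or of $R$.
\end{proof}

\subsection{\bf Two finite local systems}
Put $W^{\circ}=W\cap(\Lambda^{\circ}\times\C)$. Its fundamental group is a semi-direct product of the free groups $\pi_{1}(\C\setminus C_{\lambda})$ and $\pi_{1}(\Lambda^{\circ})$, where the second acts on the first by braids. Send the meridians in $\pi_{1}(\C\setminus C_{\lambda})$ to the lifts in $R$ of their quarter turns. By the definition of $\Lambda$, each element of $\pi_{1}(\Lambda^{\circ})$ changes this representation by an inner automorphism of $R$. Hence the representation extends to $\pi_{1}(W^{\circ})\to R$. Let $\cM$ be the resulting local system of rank two. Its monodromy around $x=\infty$ is $-1$, as we see from the system $(a,a',b,b')$.

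Let $E^{\circ}\subset E$ be given by $\lambda\in\Lambda^{\circ}$ and $y\ne\infty$. Let $\varepsilon$ be the sign character of $\sqrt{x-y}$. We indicate pull-backs by $(\lambda,x)$ and $(\lambda,y)$ with the subscripts $x$ and $y$. Then $\cK=\cM_{x}\otimes\varepsilon$ is unramified along $x=\infty$, and so it is a local system on $E^{\circ}$. Let $\cN$ be the local system on $W^{\circ}$ whose fibre at $(\lambda,y)$ is $\bar H^{1}$ of the restriction of $\cK$ to $\PP^{1}\setminus(C_{\lambda}\cup\{y\})$. Its elements are represented by cocycles. Equivalently, they are represented by affine actions of the fundamental group of this punctured sphere on $\C^{2}$, with linear part $\cK$, in which every meridian has a fixed point. We put
\[
\cH=\Hom(\cN_{y},\cM_{x}\otimes\varepsilon).
\]

\begin{proposition}\label{conv}
$(1)$ $\cN$ has rank two and finite monodromy. Its monodromy around $y=\infty$ is $-1$.\\
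$(2)$ $\cH$ extends to a local system on $E$ whose monodromy factors through $\Pi$.\\
$(3)$ There is a class $\alpha\in\bar H^{1}(\cH)$ whose periods span the fibre of $\cH$.
\end{proposition}
\begin{proof}
On the punctured sphere, $\cK$ is irreducible. Its local monodromy has eigenvalues $i,1$ at four points, and it is $-1$ at $y$. Consider the compact Galois covering which trivializes $\cK$. By the Chevalley--Weil formula \cite{CW}, the multiplicities of this representation and of its dual in the space of holomorphic $1$-forms are, in some order,
\[
-2+4\cdot\tfrac14+2\cdot\tfrac12=0\qquad\text{and}\qquad-2+4\cdot\tfrac34+2\cdot\tfrac12=2.
\]
Hence $\cN$ has rank two and only one Hodge type. Thus the flat Hermitian form on $\cN$ given by the cup product is definite. Since $R$ preserves a $\Z[i]$-lattice, so does the monodromy of $\cN$. Hence this monodromy is finite.

Let $g\in\pi_{1}(E^{\circ})$ be a meridian of $\{y=\infty\}$, a meridian of a special fibre, or the fourth power of a meridian of $\{y\in C_{\lambda}\}$. We take $x$ constant and general along $g$. We claim that the action of $g$ on the fundamental group of the punctured sphere leaves each of the above affine actions unchanged.

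In the first case $g$ acts trivially. In the second case it acts by $\sigma_{1}^{m}\sigma_{3}^{m}$. The meridians $x_{1}$ and $x_{2}$ act by affine reflections whose mirrors are not parallel. Hence they have a common fixed point and satisfy the same relations as their linear parts. So $\sigma_{1}^{m}$ changes nothing, and likewise $\sigma_{3}^{m}$. In the third case $g$ conjugates two generators $x_{0},x_{1}$ by $(x_{0}x_{1})^{\pm4}$, where $x_{0}$ is the meridian of $y$. The linear part of $x_{0}x_{1}$ has eigenvalues $-i$ and $-1$. Hence $x_{0}x_{1}$ has a fixed point and acts with order four. The claim follows.

By Schur's lemma, $g$ acts on $\cK$ by a scalar. By the claim it acts on cocycles, and so on $\cN$, by the same scalar. Hence it acts trivially on $\cH$. The fourth powers of the meridians of $\{x\in C_{\lambda}\}$ also act trivially. This proves (2). Since $\varepsilon$ has monodromy $-1$ around $y=\infty$, it also completes the proof of (1).

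For (3) we use the theorem of the fixed part \cite[Th\'eor\`eme 4.1.1]{De}: for a smooth proper morphism $f$ onto a smooth variety, every global section of $R^{1}f_{*}\C$ comes from $H^{1}$ of a smooth compactification of the total space. We apply it to a model of the Galois covering of $E^{\circ}$ which trivializes $\cK$ and $\cN_{y}$, over a dense open subset of $W^{\circ}$, and take Galois invariants. It follows that the flat section ${\rm id}$ of $\cN\otimes\cN^{*}$ comes from a class $\alpha\in\bar H^{1}(\cH)$. Since $\cK$ is irreducible on the punctured sphere, the span of the periods of $\alpha$ along this sphere has the form $\Hom(\cN/\cN_{0},\cK)$. The classes in $\cN_{0}$ have no non-zero periods, and so $\cN_{0}=0$.
\end{proof}

\section{Fundamental groups of spaces of simplices}\label{simplices}

Let $V=\C^{n}$ and let $\Gr_{k}$ be the Grassmannian of $k$-dimensional subspaces. In this section $I,J,K$ are non-empty proper subsets of $\{1,\dots,n\}$. Two of them are \emph{adjacent} if one is obtained from the other by adding one element. A basis $v_{1},\dots,v_{n}$ of $V$ determines the subspaces $F_{I}=\langle v_{j}\mid j\in I\rangle$. By equivariant resolution of singularities, the space of bases has a smooth projective $GL(V)$-equivariant compactification $Z$ on which all the maps $F_{I}:Z\to\Gr_{|I|}$ are regular. By homogeneity they are fibre bundles with connected fibres.

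Let $\cD_{k}\subset\Gr_{k}$ $(1\le k\le n-1)$ be arbitrary reduced hypersurfaces, possibly empty. For a family $\cS$ of subsets put
\[
\pi_{\cS}=\pi_{1}\Bigl(Z\setminus\bigcup_{I\in\cS}F_{I}^{-1}(\cD_{|I|})\Bigr).
\]
We write $\pi$ for this group when $\cS$ consists of all $I$. Let $N_{I}\subset\pi$ be the normal subgroup generated by the meridians of $F_{I}^{-1}(\cD_{|I|})$. Then $\pi_{\cS}$ is the quotient of $\pi$ by the $N_{I}$ with $I\notin\cS$.

\begin{proposition}\label{bubble}
There are subgroups $L_{I}$ and $\Theta_{k}$ of $\pi$ with the following properties.\\
$(1)$ The $L_{I}$ generate $\pi$, and $N_{I}$ is the normal closure of $L_{I}$.\\
$(2)$ If $I\ne J$ are not adjacent, then $[L_{I},L_{J}]=1$.\\
$(3)$ $\Theta_{k}$ normalizes every $L_{J}$. For every $I$ of size $k$, the group $A_{k}=\prod_{|K|=k}L_{K}$ is generated by $\Theta_{k}$ and the $L_{K}$ with $|K|=k$, $K\ne I$.
\end{proposition}
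\begin{proof}
{\it Step 1. Collapsing a simplex to a flag.}
Consider the space $\mathbb A$ of triples $(e,\tau,a)$, where $e$ is a basis of $V$, $\tau\in\C^{n-1}$, and $a$ is an $n\times n$ matrix. The formula
\[
v_{j}=\sum_{i}\tau_{1}\cdots\tau_{i-1}\,a_{ij}\,e_{i}
\]
gives a rational map from $\mathbb A$ to $Z$. For $|I|=k$, let $p_{I}$ and $p'_{I}$ be the minors of $a$ with columns $I$ and with rows $1,\dots,k$ and $1,\dots,k-1,k+1$ respectively. After division by a monomial in $\tau$, the Pl\"ucker vector of $F_{I}$ is
\begin{equation}\label{plucker}
e_{1}\wedge\dots\wedge e_{k-1}\wedge(p_{I}e_{k}+\tau_{k}p'_{I}e_{k+1})+\tau_{k}w_{I},
\end{equation}
where the coefficients of $w_{I}$ lie in the ideal generated by the $\tau_{l}$ with $l\ne k$.

Let $\mathbb A'$ be the closure of the graph of $(F_{I})_{I}$ in $\mathbb A\times\prod_{I}\Gr_{|I|}$. Let $Y$ be the set of its smooth points at which $F_{I}\notin\cD_{|I|}$ for all $I$. The rational map from $Y$ to $Z$ is regular outside codimension two, and so it induces a homomorphism $\pi_{1}(Y)\to\pi$.

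Put $E_{k}(e)=\langle e_{1},\dots,e_{k}\rangle$. Let $P_{k}(e)\subset\Gr_{k}$ be the line of subspaces between $E_{k-1}(e)$ and $E_{k+1}(e)$. Call $a$ \emph{good} if the sets $I$ with $p_{I}(a)=0$ have distinct sizes, satisfy $p'_{I}(a)\ne0$, and have independent differentials $dp_{I}$. Let $a$ be good. By (\ref{plucker}), near $(e,0,a)$ the space $\mathbb A'$ is the blow-up of the mutually transversal smooth centres $\{p_{I}=\tau_{|I|}=0\}$. Hence it is smooth there, and its fibre over $(e,0,a)$ is $\prod_{p_{I}(a)=0}P_{|I|}(e)$.

Let $\Omega$ be the set of bases $e$ with $E_{k}(e)\notin\cD_{k}$ for all $k$. Fix a general $e^{0}\in\Omega$ and write $E_{k},P_{k}$ for $E_{k}(e^{0}),P_{k}(e^{0})$. Then $P_{k}$ meets $\cD_{k}$ transversally. Let $B\subset Y$ be the set of points with $e=e^{0}$, $\tau=0$ and $F_{I}=E_{|I|}$ for all $I$. It is a Zariski open subset of the space of matrices, and it contains all good matrices. Its complement has codimension at least two, and so $B$ is simply connected. We use $B$ as the base point.

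Let $H_{I}$ be the connected set of good matrices at which $p_{I}$, and no other $p_{K}$, vanishes. Over $(e^{0},0,a)$ with $a\in H_{I}$, the fibre of $Y$ is $P_{k}\setminus\cD_{k}$, and it meets $B$ at the point $E_{k}$. We call it an \emph{$I$-bubble}. Let $L_{I}\subset\pi$ be the image of its fundamental group. It does not depend on $a\in H_{I}$.

{\it Step 2. Generation.}
Take a general affine line $\ell$ of matrices. It meets each $\{p_{I}=0\}$ transversally, at points of $H_{I}$, and not at infinity. For small $\epsilon\ne0$, the line $\{e^{0}\}\times\{(\epsilon,\dots,\epsilon)\}\times\ell$ maps to a general line in $V^{n}$. By Zariski's theorem its meridians generate $\pi$, and it meets every component of every $F_{I}^{-1}(\cD_{|I|})$ transversally.

As $\epsilon\to0$, the lift of this line to $\mathbb A'$ degenerates to the union of $\ell\subset B$ and one line $P_{|I|}$ for each point of each $\ell\cap H_{I}$. The divisors meet this union only on the lines $P_{|I|}$, and transversally. Hence, for small $\epsilon$, a system of meridians of the line can be deformed in $Y$ to the meridians of the bubbles, joined by paths in $B$. This proves (1).

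{\it Step 3. Sets of different sizes.}
Let $I,J$ be non-adjacent with $k=|I|<l=|J|$. Choose the rows of $a$ one after another. Take them general, except that the $k$-th row is general subject to $p_{I}=0$ and the $l$-th row is general subject to $p_{J}=0$.

The minor $p_{K}$ is a linear form in the row with index $|K|$, with coefficients $\pm p_{K\setminus\{j\}}$ for $j\in K$. The minor $p'_{K}$ is the value of the same form on the next row. Inductively, at most one minor of the preceding size vanishes, and so all these forms are non-zero. The forms for $I$ and $J$ involve exactly the variables indexed by $I$ and $J$, because $I$ and $J$ are not adjacent. Hence no other form of the same size is proportional to either of them, and they are not proportional to each other.

It follows that $a$ is good and that only $p_{I}$ and $p_{J}$ vanish at $a$. The fibre of $Y$ over $(e^{0},0,a)$ is $(P_{k}\setminus\cD_{k})\times(P_{l}\setminus\cD_{l})$. Its two factors through the point of $B$ deform to an $I$-bubble and a $J$-bubble. Hence $[L_{I},L_{J}]=1$.

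{\it Step 4. Sets of the same size.}
Fix $k$ and a general matrix $a$. The numbers $x_{I}=-p_{I}/p'_{I}$ with $|I|=k$ are distinct. Given $(s,t,\epsilon)\in\C^{3}$, add $s$ times the $(k+1)$-st row of $a$ to the $k$-th row, replace $e^{0}_{k}$ by $e^{0}_{k}+te^{0}_{k+1}$, and put $\tau_{k}=\epsilon$ and $\tau_{l}=0$ for $l\ne k$. By (\ref{plucker}), we have $F_{K}=E_{|K|}$ for $|K|\ne k$, and
\[
F_{I}=E_{k-1}+\bigl\langle(s-x_{I})(e^{0}_{k}+te^{0}_{k+1})+\epsilon e^{0}_{k+1}\bigr\rangle\in P_{k}\qquad(|I|=k).
\]
Blow up the lines $\{s=x_{I},\ \epsilon=0\}$ in $\C^{3}$ and remove the divisors $\{F_{I}\in\cD_{k}\}$. We get a smooth threefold $Y_{k}$ with a morphism to $Y$. Let $\tilde L_{I}\subset\pi_{1}(Y_{k})$ be the image of the group of the $I$-bubble over $(x_{I},0,0)$. As base point we use the strict transform of the line $\{t=\epsilon=0\}$, which maps into $B$. We show that the $\tilde L_{I}$ commute with each other.

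In the plane $t=0$, the removed curves are the lines
\[
s=x_{I}+\epsilon\eta_{j}\qquad(1\le j\le m),
\]
where $\eta_{1},\dots,\eta_{m}$ are the points of $P_{k}\cap\cD_{k}$ in a coordinate with $E_{k}=\infty$. Operations on the rows $k$ and $k+1$ move the $x_{I}$ by arbitrary M\"obius transformations. Hence, for general $a$, no three of these lines meet at a point with $\epsilon\ne0$. The data $(x,\eta)$ with this property form a connected space over which the topology is constant. So we may assume that all $x_{I}$ and $\eta_{j}$ are real, and that $\eta_{1}<\dots<\eta_{m}$.

For real $\epsilon$, consider the meridian of $x_{I}+\epsilon\eta_{j}$ in the $s$-line which is reached through the upper half plane. When $\epsilon$ passes a double point, these meridians do not change, and the two which belong to the double point commute. Hence we get elements $g^{+}_{Ij}$ for $\epsilon>0$ and $g^{-}_{Ij}$ for $\epsilon<0$. If $x_{I}<x_{J}$, then
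\begin{equation}\label{cross}
[g^{+}_{Ij},g^{+}_{Jj'}]=1\quad(j>j'),\qquad[g^{-}_{Ij},g^{-}_{Jj'}]=1\quad(j<j').
\end{equation}
In the coordinate $(s-x_{I})/\epsilon$ on the $I$-bubble, $g^{+}_{Ij}$ and $g^{-}_{Ij}$ are the meridians of $\eta_{j}$ reached from $\infty$ through the upper and the lower half plane. Let $c_{Ij}$ be the loop through $\infty$ formed by a vertical line between $\eta_{j}$ and $\eta_{j+1}$. The $c_{Ij}$ generate $\tilde L_{I}$. For either sign, $c_{Ij}$ lies in the group generated by the $g^{\pm}_{Il}$ with $l\le j$, and also in the group generated by those with $l>j$. Hence the first relation in (\ref{cross}) gives $[c_{Ij},c_{Jj'}]=1$ for $j\ge j'$, and the second gives it for $j\le j'$. This completes the proof of (2).

{\it Step 5. The diagonal subgroups.}
Apply Lemma \ref{nori} to the projection of $Y_{k}$ to the $(t,\epsilon)$-plane. It shows that $\pi_{1}(Y_{k})$ is generated by the $s$-line with $t=0$ and small $\epsilon\ne0$, and so by the $\tilde L_{I}$. The morphism $F_{I}:Y_{k}\to P_{k}\setminus\cD_{k}$ is an isomorphism on the $I$-bubble and is constant on the other bubbles. Hence the maps $F_{I}$ identify $\pi_{1}(Y_{k})$ with the direct product of the $\tilde L_{I}$. Under this identification, a $t$-line with $\epsilon=0$ and general $s$ gives the diagonal subgroup. Let $\Theta_{k}$ be its image in $\pi$. The second assertion of (3) follows.

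For $a\in H_{J}$, the space $Y$ contains the family of bubbles $P_{|J|}(e)\setminus\cD_{|J|}$ over all $e\in\Omega$, with the section $E_{|J|}(e)$. By Lemma \ref{nori}, the group of the bubble over $e^{0}$ has normal image in the fundamental group of this family. Hence every loop obtained by moving $e$ in $\Omega$, with $\tau=0$ and a fixed general matrix, normalizes $L_{J}$. The elements of $\Theta_{k}$ are such loops.
\end{proof}

Let $\pi^{[p,q]}$ be the subgroup of $\pi$ generated by the $A_{k}$ with $p\le k\le q$. It is trivial if $p>q$.

\begin{corollary}\label{commute}
$(1)$ If $I\ne J$ and $|I|=|J|$, then $[N_{I},N_{J}]=1$.\\
$(2)$ Suppose that $\cS$ is not contained in a pair of adjacent sets. Then there are $I\ne J$ in $\cS$ such that the images of $N_{I}$ and $N_{J}$ in $\pi_{\cS}$ commute.\\
$(3)$ Let $u$ and $v$ lie in the normal closures of $A_{k-1}$ and $A_{k+1}$ in $\pi^{[k-1,k+1]}$ respectively. Then $[u,v]$ lies in an abelian normal subgroup of $\pi$.
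\end{corollary}
\begin{proof}
(1) We show by induction on $q-p$ that the normal closures of $L_{I}$ and $L_{J}$ in $\pi^{[p,q]}$ commute whenever $I\ne J$ have the same size $k\in[p,q]$. Put
\[
P=\pi^{[p,k-1]},\qquad P'=\pi^{[p,k-2]},\qquad Q=\pi^{[k+1,q]}.
\]
Then $P$ commutes with $Q$, and $P'$ commutes with $A_{k}$. We claim that every element of $P$ is a product $g_{2}g_{1}$ of elements of $P$ such that $g_{1}$ normalizes $L_{I}$ and $g_{2}$ normalizes $L_{J}$.

We may assume $p<k$. For $|K|=k-1$, let $M_{K}$ be generated by the $P'$-conjugates of $L_{K}$. By induction the $M_{K}$ commute with each other, and so they are normal in $P$. The product $M'$ of the $M_{K}$ with $K\not\subset I$ centralizes $L_{I}$. The product $M''$ of the $M_{K}$ with $K\not\subset J$ centralizes $L_{J}$. At most one $K$ is contained in both $I$ and $J$. Hence $P=M''M'\langle P',\Theta_{k-1}\rangle$ by Proposition \ref{bubble}(3), and the claim follows.

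The same holds for $Q$, and so for $PQ$. Since $L_{I}$ and $L_{J}$ commute, every $PQ$-conjugate of $L_{I}$ commutes with $L_{J}$. For each $I$ of size $k$, consider the subgroup generated by the $PQ$-conjugates of $L_{I}$. These subgroups commute with each other, and hence they are normal in $\pi^{[p,q]}$. This completes the induction.

(2) By (1) we may assume that the members of $\cS$ have distinct sizes. Then, for $I\in\cS$, the groups $L_{I}$ and $\Theta_{|I|}$ have the same image in $\pi_{\cS}$. These images generate $\pi_{\cS}$ and normalize each other. Hence $L_{I}$ and $N_{I}$ have the same image. No three sets are pairwise adjacent, and so $\cS$ contains two non-adjacent sets. We apply Proposition \ref{bubble}(2) to them.

(3) For $|J|=k$, let $N^{J}$ be the product of the $N_{K}$ with $|K|=k$ and $K\ne J$. Modulo $N^{J}$, the group $A_{k}$ coincides with $\Theta_{k}$, and so it normalizes the commuting subgroups $A_{k-1}$ and $A_{k+1}$. Hence $[u,v]\in\bigcap_{J}N^{J}$. By (1), this normal subgroup commutes with every $N_{J}$ with $|J|=k$, and so it is abelian.
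\end{proof}

\section{Proof of Theorem \ref{main}}

Fix an integer $s\ge1$ and put $n=4s+4$. We call a subset $I$ a \emph{vertex} if $2\le|I|\le n-2$. We call a pair $I\subset J$ of adjacent vertices an \emph{edge}. We write $\Fl_{k,k+1}$, and so on, for the varieties of partial flags in $V$.

\subsection{\bf The branch divisors}
Fix a non-degenerate symmetric bilinear form on $V$ and a vector $h$ with $(h,h)=1$. For a non-degenerate subspace $F$, let $h_{F}$ be the orthogonal projection of $h$ to $F$, and put
\[
d(F)=(h_{F},h_{F}).
\]
If a basis $(v_{i})$ of $F$ has Gram matrix $\mathsf Q$ and $w_{i}=(v_{i},h)$, then $d(F)={}^{t}w\,\mathsf Q^{-1}w$. Hence $d$ is a rational function on $\Gr_{k}$. At a general degenerate $F$, the function $\det\mathsf Q$ has a simple zero and the radical of $F$ is not orthogonal to $h$. So $d$ has a simple pole along the divisor of degenerate subspaces. For a general flag $(F\subset F')\in\Fl_{k,k+1}$ and a generator $\nu$ of $F'\cap F^{\perp}$, we have
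\begin{equation}\label{pyth}
d(F')-d(F)=\frac{(h,\nu)^{2}}{(\nu,\nu)}.
\end{equation}

\begin{lemma}\label{dist}
Let $2\le k\le n-3$, and consider the rational map $\psi=(d(F),d(F'))$ from $\Fl_{k,k+1}$ to $\PP^{1}\times\PP^{1}$ on its domain of definition. Its general fibre is connected and has finite fundamental group. Over all but finitely many points $(x,y)$ with $x\ne y$, there is a point at which $\psi$ is smooth.
\end{lemma}
\begin{proof}
A flag in a general fibre splits $V$ into three orthogonal summands, and $h$ into three components with given non-zero squares. By Witt's theorem the fibre is $O_{n-1}(\C)/(O_{k-1}(\C)\times O_{n-k-2}(\C))$. This gives the first assertion.

Consider the tuples $v_{1},\dots,v_{k+1}$ which are linearly independent together with $h$. The map which sends such a tuple to its data $(\mathsf Q,w)$ is a submersion. Since $k+2<n$, its image contains all data for which the Gram matrix of $v_{1},\dots,v_{k+1},h$ has corank at most one. Hence it suffices to give suitable families of data.

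Take $\mathsf Q={\rm diag}(q_{1},q_{2},1,\dots,1,q_{3})$ and $w=(1,1,0,\dots,0,1)$. Then $x=q_{1}^{-1}+q_{2}^{-1}$ and $y=x+q_{3}^{-1}$. Allowing $q_{3}=0$, this treats all points with $x\ne\infty$. Next put $q_{3}=0$, $w_{k+1}=0$ and $\mathsf Q_{1,k+1}=\mathsf Q_{k+1,1}=1$. Then $x=q_{1}^{-1}+q_{2}^{-1}$ and $y=q_{2}^{-1}$. At $q_{1}=0$, this treats the points $(\infty,y)$ with $y\ne0,\infty$.
\end{proof}

For $2\le k\le n-2$, let $D_{k}\subset\Gr_{k}\times\Lambda$ be the closure of $\{(F,\lambda)\mid d(F)\in C_{\lambda}\}$. For a vertex $I$, let $D_{I}\subset Z\times\Lambda$ be the inverse image of $D_{|I|}$ under $F_{I}$. Every component of $D_{I}$ dominates both $Z$ and $\Lambda$. For a family $\cS$ of vertices put
\[
U_{\cS}=(Z\times\Lambda)\setminus\bigcup_{I\in\cS}D_{I}.
\]
Let $G_{\cS}$ be the quotient of $\pi_{1}(U_{\cS})$ by the fourth powers of all meridians of these divisors. We write $U$ and $G$ when $\cS$ consists of all vertices.

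We apply Section \ref{simplices} to the fibres $\cD_{k}$ of the $D_{k}$ over a fixed general $\lambda$, with $\cD_{1}=\cD_{n-1}=\emptyset$. Since $\Lambda$ is simply connected, $\pi_{\cS}\to\pi_{1}(U_{\cS})$ is onto by Lemma \ref{nori}. It maps $N_{I}$ onto the normal subgroup generated by the meridians of $D_{I}$.

\begin{proposition}\label{solv}
The group $G$ is virtually solvable.
\end{proposition}
\begin{proof}
We show by induction on $|\cS|$ that $G_{\cS}$ is virtually solvable. Suppose first that $\cS$ is not contained in an edge, and take $I,J$ as in Corollary \ref{commute}(2). The kernel of
\[
G_{\cS}\longrightarrow G_{\cS\setminus\{I\}}\times G_{\cS\setminus\{J\}}
\]
is the intersection of two commuting subgroups. Hence it is abelian, and the induction applies.

It remains to treat the case where $\cS$ is an edge with sizes $k$ and $k+1$. Let $U'$ be the complement in $\Fl_{k,k+1}\times\Lambda$ of the inverse images of $D_{k}$ and $D_{k+1}$. The space of bases is a Zariski locally trivial bundle over $\Fl_{k,k+1}$ with rational fibre. Hence $U_{\cS}$ is proper over $U'$ and birational over $U'$ to a product $U'\times\PP^{N}$. So $\pi_{1}(U_{\cS})=\pi_{1}(U')$.

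Let $U''\subset U'$ be the open set on which $(\lambda,\psi)$ is defined and takes values in $E$. By Lemmas \ref{nori} and \ref{dist}, the map $\pi_{1}(U'')\to\pi_{1}(E)$ is onto with finite kernel. Each meridian in the definition of $\Pi$ is the image of a meridian of $D_{k}$ or $D_{k+1}$. Hence $G_{\cS}$ modulo a finite normal subgroup is a quotient of $\Pi$. We conclude by Proposition \ref{edge}(1).
\end{proof}

\subsection{\bf Cohomology classes attached to edges}
Let $\delta_{k}$ be the sign character of $\sqrt{\det\mathsf Q}$ on $\Gr_{k}$. We define a finite local system on $\Gr_{k}\times\Lambda$ by
\[
\cV_{k}=(\lambda,d)^{*}\cM\otimes\delta_{k}\quad(k\text{ even}),\qquad\cV_{k}=(\lambda,d)^{*}\cN\otimes\delta_{k}\quad(k\text{ odd}).
\]
Both tensor factors have monodromy $-1$ around the degenerate subspaces. Hence $\cV_{k}$ is a local system on $(\Gr_{k}\times\Lambda^{\circ})\setminus D_{k}$.

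By (\ref{pyth}), we have $\delta_{k}\otimes\delta_{k+1}=\psi^{*}\varepsilon$ on $\Fl_{k,k+1}$. Hence, for odd $k$, the system $\Hom(\cV_{k},\cV_{k+1})$ is the pull-back of $\cH$ by $(\lambda,d(F'),d(F))$. For even $k$, it is the pull-back of $\cH^{*}\cong\bar{\cH}$ by $(\lambda,d(F),d(F'))$. In particular it is unramified along the special fibres. We pull back $\alpha$ or $\bar\alpha$ and obtain a class
\[
\alpha_{k}\in\bar H^{1}(\Hom(\cV_{k},\cV_{k+1})).
\]
We denote the pull-backs to $Z\times\Lambda$ by $\cV_{I}$ for a vertex $I$, and by $\alpha_{IJ}$ for an edge $I\subset J$. Let $V_{I}$ be the fibre of $\cV_{I}$. The system $\Hom(\cV_{I},\cV_{J})$ is a local system on $U_{\{I,J\}}$. So we have a homomorphism with finite image
\[
\theta:\pi_{1}(U)\longrightarrow\prod_{\text{edges }I\subset J}GL(\Hom(V_{I},V_{J})).
\]
It factors through $G$ by Proposition \ref{conv}(2). From now on we use the same symbols for subgroups of $\pi$ and for their images in $\pi_{1}(U)$.

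\begin{lemma}\label{periods}
$(1)$ For each vertex $I$ there is $s_{I}\in L_{I}$ such that $\theta(s_{I})$ is $-1$ on the edges which contain $I$ and is $1$ on the other edges.\\
$(2)$ For each edge $I\subset J$, the periods of $\alpha_{IJ}$ on $\langle L_{I},L_{J}\rangle\cap\ker\theta$ span $\Hom(V_{I},V_{J})$.
\end{lemma}
\begin{proof}
(1) We work over the fixed $\lambda$. The group $L_{I}$ acts trivially on $V_{K}$ for $K\ne I$, and it maps onto $\pi_{\{I\}}$. So it suffices to show that $-1$ lies in the monodromy group of $\cV_{I}$. By Lemma \ref{dist}, the general fibre of $d$ is connected. Hence each member of a standard system of meridians in $\C\setminus C_{\lambda}$ is the image of a meridian of $\cD_{|I|}$. The character $\delta_{|I|}$ is trivial on these four meridians, and so their product acts as $-1$.

(2) A dominant morphism of smooth varieties has image of finite index on fundamental groups. Hence, by Proposition \ref{conv}(3), the periods of $\alpha_{IJ}$ on $U_{\{I,J\}}$ span $\Hom(V_{I},V_{J})$. This remains true on any subgroup of finite index. Since $\langle L_{I},L_{J}\rangle$ maps onto $\pi_{1}(U_{\{I,J\}})$, the assertion follows.
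\end{proof}

\begin{lemma}\label{bundle}
Let $3\le k\le n-3$, $\mathcal F=\Fl_{k-1,k,k+1}\times\Lambda$, $\mathcal G=\Fl_{k-1,k+1}\times\Lambda$ and $\cL=\Hom(\cV_{k-1},\cV_{k+1})$. There are Zariski open sets $\mathcal F^{*}\subset\mathcal F$ and $\mathcal G^{*}\subset\mathcal G$, with complements of codimension at least two and with $\mathcal F^{*}$ lying over $\mathcal G^{*}$, such that $\alpha_{k}\cup\alpha_{k-1}\in H^{2}(\mathcal F^{*},\cL)$ is defined and is pulled back from $H^{2}(\mathcal G^{*},\cL)$.
\end{lemma}
\begin{proof}
Normal varieties are smooth in codimension one. So we can choose $\mathcal G^{*}$ such that its normalization $\mathcal G'$ in the covering defined by $\cL$ is smooth. We choose $\mathcal F^{*}$ over $\mathcal G^{*}$ such that its normalization in the covering defined by $\Hom(\cV_{k-1},\cV_{k})\oplus\Hom(\cV_{k},\cV_{k+1})$ is smooth. Then the cup product is defined.

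We may compute $H^{2}(\mathcal F^{*},\cL)$ with the covering $\mathcal F^{*}\times_{\mathcal G}\mathcal G'$. This is the complement of a subset of codimension at least two in a $\PP^{1}$-bundle over $\mathcal G'$. Hence
\[
H^{2}(\mathcal F^{*},\cL)=H^{2}(\mathcal G^{*},\cL)\oplus H^{0}(\mathcal G^{*},\cL)\,\xi,
\]
where $\xi$ is the relative hyperplane class. By Lemma \ref{periods}(1), the monodromy group of $\cL$ contains $-1$. So the second summand is zero.
\end{proof}

We need one more subset of codimension at least two. It is the closure in $\Fl_{k-1,k,k+1}$ of the set on which the three values of $d$ are defined and equal. Indeed, if the common value is finite, then by (\ref{pyth}) the vector $h$ is orthogonal to a plane determined by the flag. If it is infinite, then all three subspaces are degenerate.

\subsection{\bf Construction of the surface}
For a morphism $\gamma:\PP^{1}\to Z$ put $S=\PP^{1}\times\Lambda$, and let $U_{S}\subset S$ be the inverse image of $U$.

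\begin{lemma}\label{curve}
There is a morphism $\gamma$ with the following properties.\\
$(1)$ For each vertex $I$, the function $d$ is a morphism to $\PP^{1}$ near the curve $F_{I}\circ\gamma$. Put $d_{I}=d\circ F_{I}\circ\gamma$. For two consecutive edges $I\subset J\subset K$, the values $d_{I},d_{J},d_{K}$ are nowhere all equal.\\
$(2)$ For two consecutive edges $I\subset J\subset K$, the induced map $S\to\mathcal F$ sends all but finitely many points into $\mathcal F^{*}$.\\
$(3)$ The homomorphism $\pi_{1}(U_{S})\to\pi_{1}(U)$ is onto and has central kernel.
\end{lemma}
\begin{proof}
Take a dense Zariski open set $Z^{\circ}$ of bases over which $\bigcup D_{I}$ is finite and \'etale. Then $U$ restricts to a fibre bundle $U^{\circ}\to Z^{\circ}$. The fundamental group $\Phi$ of its fibre is free and non-abelian. Let $B_{1},\dots,B_{N}$ be the divisors in $Z\setminus Z^{\circ}$. We first find $\gamma$ such that
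\begin{enumerate}
\item[(a)] $\pi_{1}(\gamma^{-1}(Z^{\circ}))\to\pi_{1}(Z^{\circ})$ is onto;
\item[(b)] $\gamma$ crosses each $B_{i}$ transversally at some smooth point of $Z\setminus Z^{\circ}$.
\end{enumerate}

Regard $Z^{\circ}$ as an open subset of $V^{n}$. By Zariski's theorem, there is a line $v_{0}+\C v_{1}$ in $V^{n}$ on which finitely many loops, not passing through $v_{0}$, generate $\pi_{1}(Z^{\circ})$. A small disc transversal to $B_{i}$ at a general point is given by a Laurent series with values in $V^{n}$. Choose distinct $t_{i}\in\C^{*}$. Choose a rational map $\gamma_{1}$ from $\PP^{1}$ to $V^{n}$, with $\gamma_{1}(0)=v_{0}$, whose expansion at each $t_{i}$ agrees with the $i$-th series to high order. Let $f$ be a polynomial with $f(0)=1$ which vanishes to high order at the $t_{i}$, and put
\[
\gamma(t)=\gamma_{1}(t)+\epsilon\,t^{-1}f(t)\,v_{1}.
\]
Then (b) holds. As $\epsilon\to0$, the map $u\mapsto\gamma(\epsilon/u)$ tends to $v_{0}+uv_{1}$ uniformly on compact subsets of $\C^{*}$. So (a) holds for small $\epsilon\ne0$.

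Conditions (a) and (b) persist when we translate $\gamma$ by an element of $GL(V)$ near the identity. The flag varieties are homogeneous. Hence, by Kleiman's theorem on the dimension of the intersection with a general translate \cite{Kl}, a general such translate satisfies (1) and (2).

Let $U_{S}^{\circ}$ be the inverse image of $U^{\circ}$. By (a), the map $\pi_{1}(U_{S}^{\circ})\to\pi_{1}(U^{\circ})$ is onto. Let $\Psi$ be its kernel. Since $\Phi$ has trivial centre, it injects into both groups as a normal subgroup. Hence $\Psi\cap\Phi=1$, and $\Psi$ centralizes $\Phi$. The kernel of $\pi_{1}(U^{\circ})\to\pi_{1}(U)$ is normally generated by the meridians of the $B_{i}\times\Lambda$. By (1) and (b), they lift to loops which are trivial in $U_{S}$. Hence the kernel of $\pi_{1}(U_{S})\to\pi_{1}(U)$ is the image of $\Psi$.

By (1), the projection $U_{S}\to\PP^{1}$ is onto. So $\Phi$ maps onto $\pi_{1}(U_{S})$ by Lemma \ref{nori}. Thus the image of $\Psi$ is central.
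\end{proof}

Let $\pi'$ be the kernel of $\theta$ on $\pi_{1}(U_{S})$. Let $X$ be a resolution of the normalization of $S$ in the corresponding finite covering. Then $X$ is a smooth projective surface, and $\pi_{1}(X)$ is a quotient of $\pi'$.

\begin{proposition}\label{nilp}
The group $\pi_{1}(X)$ is virtually nilpotent.
\end{proposition}
\begin{proof}
A general line $\{t\}\times\Lambda$ meets every component of every $D_{I}$ transversally. Let $G'$ be the quotient of $\pi_{1}(U_{S})$ by the fourth powers of the meridians on this line. By Lemma \ref{curve}(3), $G'$ is a central extension of $G$. So it is virtually solvable by Proposition \ref{solv}. All conjugates of these fourth powers lie in $\pi'$ and bound discs in $X$. Hence $\pi_{1}(X)$ is a quotient of a subgroup of $G'$. It is a virtually solvable K\"ahler group, and so it is virtually nilpotent by Delzant's theorem \cite{Dz}.
\end{proof}

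The systems $\Hom(\cV_{I},\cV_{J})$ are trivial on $X$. So we have classes $\alpha_{IJ}\in H^{1}(X,\C)\otimes\Hom(V_{I},V_{J})$.

\begin{proposition}\label{square}
Let $I\subset K$ be vertices with $|K|=|I|+2$, and let $J,J'$ be the two vertices between them. Then
\[
\alpha_{JK}\cup\alpha_{IJ}=\alpha_{J'K}\cup\alpha_{IJ'}\quad\text{in }H^{2}(X,\C)\otimes\Hom(V_{I},V_{K}).
\]
\end{proposition}
\begin{proof}
The two maps $S\to\mathcal F$ given by $J$ and $J'$ have the same projection to $\mathcal G$. By Lemmas \ref{bundle} and \ref{curve}(2), the two classes agree on the inverse image of the complement of a finite subset of $S$. Hence their difference is a linear combination of classes of curves which are contracted by $X\to S$. The intersection matrix of these curves is negative definite. So it suffices to show that $\alpha_{JK}\cup\alpha_{IJ}$ has degree zero on every contracted curve. The argument for $J'$ is the same.

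Suppose that a curve is contracted to $(t,\lambda)\in S$. By Lemma \ref{curve}(1), we have $d_{I}(t)\ne d_{J}(t)$ or $d_{J}(t)\ne d_{K}(t)$. Assume the first; the second case is the same. Take a small neighbourhood of $(t,\lambda)$, and let $X_{0}$ be the component of its inverse image which contains the curve. The group $\pi_{1}(X_{0})$ is generated by loops over $U_{S}$. The map used to define $\alpha_{IJ}$ sends them into a neighbourhood as in Proposition \ref{edge}(2), and so their images in $\Pi$ have finite order. The periods of $\alpha$ depend only on images in $\Pi$, and they lie in a vector space. Hence $\alpha_{IJ}$ vanishes on $X_{0}$, and the degree is zero.
\end{proof}

Put $L=\bigoplus_{I}V_{I}$ and
\[
\omega=\sum(-1)^{|\{i\in I\mid i<j\}|}\,\alpha_{I,I\cup\{j\}}\in H^{1}(X,\C)\otimes\End(L),
\]
where the sum is over all edges. The two paths from $I$ to $K$ in Proposition \ref{square} receive opposite signs. Hence we have
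\begin{equation}\label{flat}
\omega\cup\omega=0.
\end{equation}

\subsection{\bf Unitriangular subgroups}
By Proposition \ref{nilp}, $\pi_{1}(X)$ has a torsion-free nilpotent subgroup $\Gamma$ of finite index. It is the fundamental group of a smooth projective surface. We first prove:

\begin{theorem}\label{unitri}
The group $\Gamma$ contains a subgroup isomorphic to $U_{s+1}(\Z)$.
\end{theorem}
\begin{proof}
Put $I_{k}=\{1,\dots,k\}$. By Lemma \ref{periods}(2), for $2\le k\le n-3$ we can choose $w_{k}\in\langle L_{I_{k}},L_{I_{k+1}}\rangle\cap\ker\theta$ such that the periods $\phi_{k}=\alpha_{I_{k}I_{k+1}}(w_{k})$ satisfy
\[
\phi_{n-3}\circ\dots\circ\phi_{3}\circ\phi_{2}\ne0.
\]
Put $u_{k}=[s_{I_{k}},[s_{I_{k+1}},w_{k}]]\in\ker\theta$. By the equivariance of periods, the period of $u_{k}$ is $4\phi_{k}$ on the edge $I_{k}\subset I_{k+1}$ and is zero on all other edges. Moreover $u_{k}$ lies in the normal closure of $A_{k}$ in $\pi^{[k,k+1]}$, and also in that of $A_{k+1}$. Lift $u_{k}$ to $\pi'$. Replace it by a positive power whose image in $\pi_{1}(X)$ lies in $\Gamma$, and denote this image by $\bar u_{k}$. Then $\omega(\bar u_{k})\in\End(L)$ is a non-zero multiple of $\phi_{k}$.

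For $1\le j\le2s$, consider $[u_{2j},u_{2j+1}]\in\pi^{[2j,2j+2]}$. By Corollary \ref{commute}(3), it lies in an abelian normal subgroup of $\pi_{1}(U)$. By Proposition \ref{bubble}(2), the elements with indices $i$ and $j$ commute if $|i-j|\ge2$. Let $\mathfrak g$ be the rational Malcev Lie algebra of $\Gamma$, and put
\[
Y_{j}=\log[\bar u_{2j},\bar u_{2j+1}]\in\mathfrak g.
\]
By Lemma \ref{curve}(3), it follows that the elements
\begin{equation}\label{serre}
[Y_{i},Y_{j}]\quad(|i-j|\ge2),\qquad[Y_{i},[Y_{i},Y_{j}]]\quad(|i-j|=1)
\end{equation}
are central in $\mathfrak g$.

Let $\mathfrak f$ be the free Lie algebra on $2s$ generators, and let $\mathfrak r$ be the ideal generated by the expressions (\ref{serre}). These are Serre's relations, and so $\mathfrak f/\mathfrak r=\mathfrak n_{2s+1}$. The homomorphism $\mathfrak f\to\mathfrak g$ given by the $Y_{j}$ kills $[\mathfrak f,\mathfrak r]$. Hence it kills every homogeneous element of $\mathfrak r$ of degree at least four. Put
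\[
Z_{j}=[Y_{2j-1},Y_{2j}]\qquad(1\le j\le s).
\]
The corresponding elements of $\mathfrak n_{2s+1}$ are the matrix units in the positions $(2j-1,2j+1)$. They satisfy Serre's relations for $\mathfrak n_{s+1}$, and these relations have degrees four and six in $\mathfrak f$. Hence the $Z_{j}$ satisfy them too, and we get a homomorphism $\iota:\mathfrak n_{s+1}\to\mathfrak g$.

The centre of $\mathfrak n_{s+1}$ has dimension one, and its image is spanned by the iterated bracket of $Z_{1},\dots,Z_{s}$. Apply Theorem \ref{formal} and (\ref{flat}) to the covering of $X$ with fundamental group $\Gamma$. The resulting homomorphism $\gr\Gamma\otimes\C\to\End(L)$ sends the class of this bracket in degree $4s$ to a non-zero multiple of $\phi_{n-3}\circ\dots\circ\phi_{2}$. So $\iota$ is injective on the centre. Every non-zero ideal of a nilpotent Lie algebra meets the centre, and so $\iota$ is injective.

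For some integer $m\ge1$, all the elements $\exp(mZ_{j})$ lie in $\Gamma$. Multiplication of the generators by $m$ extends to an automorphism of $\mathfrak n_{s+1}$. Hence these elements generate a subgroup isomorphic to $U_{s+1}(\Z)$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
A finitely generated torsion-free nilpotent group embeds in $U_{s+1}(\Z)$ for some $s$ (see \cite[Chapter 5]{Sg}). So the torsion-free case follows from Theorem \ref{unitri}.

In general the torsion subgroup $T$ of $\Delta$ is finite, and $\Delta$ is residually finite. Hence $\Delta$ embeds in $(\Delta/T)\times Q$ for a finite nilpotent quotient $Q$ of $\Delta$. So it embeds in $\Gamma\times Q$, with $\Gamma$ as above. Every finite group is the fundamental group of a smooth projective variety \cite{Se}. We take the product of the two varieties and cut it down to a surface by the Lefschetz hyperplane theorem.
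\end{proof}

\begin{proof}[{\bf Proof of Corollaries \ref{cor1} and \ref{cor2}}]
In Corollary \ref{cor1}, the implication $(2)\Rightarrow(3)$ is clear. The implication $(3)\Rightarrow(1)$ follows from \cite{Dz}, since subgroups of finitely generated nilpotent groups are finitely generated.

Assume (1). Take a torsion-free nilpotent normal subgroup $\Delta_{0}$ with finite quotient $Q=\Delta/\Delta_{0}$. Embed $\Delta_{0}$ in a nilpotent group $\Gamma=\pi_{1}(X)$ by Theorem \ref{main}. By the Kaloujnine--Krasner embedding, $\Delta$ is a subgroup of the wreath product $\Gamma^{Q}\rtimes Q$. By \cite{Se}, $Q$ acts freely on a simply connected smooth projective variety $Y$. The permutation action of $Q$ on $X^{Q}$ has a fixed point. Hence $(X^{Q}\times Y)/Q$ has fundamental group $\Gamma^{Q}\rtimes Q$, and the Lefschetz theorem gives (2).

Every unipotent $\Q$-algebraic group embeds in a unitriangular group. Hence Corollary \ref{cor2} follows from Theorem \ref{unitri}.
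\end{proof}

\section{Examples}

\begin{example}
Take $s=2^{d-1}$. The Lie algebra $\mathfrak n_{s+1}$ has derived length $d$. Hence our construction with $n=2^{d+1}+4$ gives a projective surface whose fundamental group is torsion-free nilpotent of derived length at least $d$. For $n=20$ this group is not virtually metabelian.
\end{example}

\begin{example}
Let $\Delta=\Z\ltimes_{\phi}\Z^{m}$ with $\phi\in GL_{m}(\Z)$. By Corollary \ref{cor1}, $\Delta$ embeds in a virtually solvable K\"ahler group if and only if all eigenvalues of $\phi$ are roots of unity. There is no condition on the Jordan blocks. In contrast, ${\bf U}_{\Delta}$ is abelian exactly when $\phi$ is semi-simple (see \cite{K}). The two conditions together say that $\Delta$ is virtually abelian, which is the restriction found in \cite{BC} for aspherical K\"ahler manifolds.
\end{example}

\section{Remarks}

\begin{remark}
In Theorem \ref{main} we cannot replace subgroups by quotients. Suppose that a K\"ahler group $\pi_{1}(X)$ maps onto $U_{3}(\Z)$. Then there are independent classes $\xi,\eta\in H^{1}(X,\C)$ with $\xi\cup\eta=0$. Theorem \ref{formal} applies to $\xi\otimes P+\eta\otimes Q$ for arbitrary square matrices $P,Q$ of the same size. Hence $\pi_{1}(X)$ is not nilpotent.
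\end{remark}

\begin{remark}
The results of Section \ref{simplices} hold for all hypersurfaces $\cD_{k}$. The particular pencil of Section \ref{pencil} is needed in the compact setting because two colliding meridians never act by parallel reflections. This gives Proposition \ref{edge}(2), and so it removes the contribution of the exceptional curves in Proposition \ref{square}.
\end{remark}

\end{document}
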